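\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The Unit Normal, Flatness and Parameterizations]{The Unit Normal Vector, Reifenberg Flatness and Bi-Lipschitz Parameterizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
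\subjclass[2020]{Primary 28A75. Secondary 30L10, 49Q15.}
\keywords{Reifenberg flatness, chord-arc surfaces, BMO, sets of finite perimeter, bi-Lipschitz parameterization}

\begin{abstract}
We prove that, for every set of locally finite perimeter in $\ree$, the BMO norm of the unit normal bounds the Reifenberg flatness of the boundary, linearly and with a dimensional constant. Ahlfors regularity and corkscrew points follow as soon as this norm is below its trivial upper bound $1$. We then show that for $n\ge2$ flatness cannot be upgraded to a bi-Lipschitz parameterization, however small the norm is. This answers a question of Heinonen and Semmes in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hypersurfaces whose unit normal has small mean oscillation form a scale invariant substitute for $C^1$ hypersurfaces. They were introduced by Semmes \cite{Se1,Se2,Se3} under the name of chord-arc surfaces with small constant, and they have become a standard setting for the study of harmonic measure \cite{KT1,KT2} and of layer potentials \cite{HMT,MMMMM}. A basic problem is to decide how much geometry the oscillation of the normal controls by itself.

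Semmes, and after him Kenig and Toro, made flatness part of the definition. Hofmann, Mitrea and Taylor \cite{HMT} derived flatness from small oscillation for Ahlfors regular domains with a two-sided John condition. Bortz and Engelstein \cite[Theorem 2.1]{BE} weakened the John condition to a two-sided corkscrew condition, by a compactness argument that gives no rate. The corkscrews were then removed by Bortz, Engelstein, Goering, Toro and Zhao \cite{BEGTZ}. A height bound linear in the BMO norm is given in the monograph of Mar\'in, Martell, D.~Mitrea, I.~Mitrea and M.~Mitrea \cite{MMMMM}. These results assume Ahlfors regularity, and the smallness they require depends on the regularity constant.

Our first result, Theorem \ref{main.thm}, removes the remaining hypothesis. Take any set of locally finite perimeter whose normal has mean oscillation at most $\delta<1$. Then its boundary is Ahlfors regular, has corkscrew points on both sides, and is $C(n)\delta$-flat in the sense of Reifenberg \cite{Re}. The range $\delta<1$ and the linear rate are both optimal.

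The strongest conclusion one could hope for is that such a boundary is a bi-Lipschitz image of $\rn$. Semmes \cite{Se2} constructed $W^{1,p}$ parameterizations, and quasisymmetric ones when $n=2$. Bi-Lipschitz parameterizations exist under additional curvature or square function conditions \cite{To1,To2,DT,Me}. Whether small oscillation suffices when $n\ge 2$ is Question 7 of Heinonen and Semmes \cite{HS}, which the recent survey \cite{DPT} lists as open. Our second result, Theorem \ref{example.thm}, shows that the answer is no for every $n\ge2$. We construct a domain whose normal is in VMO and has arbitrarily small BMO norm, but no open piece of whose boundary is bi-Lipschitz equivalent to a subset of $\rn$.

\subsection{Definitions}

Balls $B(x,r)\subset\ree$ are open, $|A|$ is Lebesgue measure, $H^n$ is Hausdorff measure, and $\omega_n$ is the volume of the unit ball of $\rn$. The letters $c$ and $C$ denote positive constants that depend only on $n$. A map $G$ is $L$-bi-Lipschitz if $L^{-1}|x-y|\le|G(x)-G(y)|\le L|x-y|$ for all $x,y$ in its domain.

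Since we assume no topology, we must first say what the boundary is. Our reference for sets of finite perimeter is \cite{Ma}.

\begin{definition}[Boundary, Normal and Surface Measure]
Let $E\subset\ree$ have locally finite perimeter. Its Gauss--Green measure is $\mu=-D\chi_E=\nu\sigma$, where $\nu$ is the outer unit normal and $\sigma=|\mu|$ is the restriction of $H^n$ to the reduced boundary $\partial^*E$. We put $\Sigma=\spt\sigma$. By \cite[Proposition 12.19]{Ma},
\[
\Sigma=\{x:\ 0<|E\cap B(x,r)|<|B(x,r)|\text{ for all }r>0\}.
\]
Thus $\ree\setminus\Sigma$ is the union of two disjoint open sets: the set $\om^+$ of points near which $\chi_E=1$ a.e., and the set $\om^-$ of points near which $\chi_E=0$ a.e. A connected set that misses $\Sigma$ lies in one of them.
\end{definition}

The next two conditions are the hypotheses of \cite{BE}. For us they will be conclusions.

\begin{definition}[Ahlfors Regularity and Corkscrews]
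A closed set $S$ is Ahlfors regular up to scale $R$ if $H^n(S\cap B(x,r))$ is comparable to $r^n$, uniformly for $x\in S$ and $r<R$. An open set $\om$ satisfies the two-sided corkscrew condition up to scale $R$ if there is an $M$ such that, for $x\in\partial\om$ and $r<R$, both $B(x,r)\cap\om$ and $B(x,r)\setminus\om$ contain a ball of radius $r/M$.
\end{definition}

If $E=\om$ satisfies both conditions, then $\Sigma=\partial\om$ and $\sigma=H^n|_{\partial\om}$, so our notation agrees with that of \cite{BE}.

\begin{definition}[Reifenberg Flatness]
For $Q\in\Sigma$ and $r>0$ let
\[
\Theta(Q,r)=\frac1r\inf_P D[\Sigma\cap B(Q,r),P\cap B(Q,r)],
\]
where $P$ runs over hyperplanes through $Q$ and $D[A,A']=\sup_{A}\dist(\cdot,A')+\sup_{A'}\dist(\cdot,A)$. Note that $\Theta\le2$. The set $\Sigma$ is vanishing Reifenberg flat if $\Theta(Q,r)\to0$ as $r\to0$, locally uniformly in $Q$.
\end{definition}

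\begin{definition}[Oscillation, BMO and VMO]
For $x\in\Sigma$, $r>0$ and $p=1,2$ let
\[
\nu_{x,r}=\fint_{B(x,r)}\nu\,d\sigma,\qquad
\osc_p(x,r)=\Big(\fint_{B(x,r)}|\nu-\nu_{x,r}|^p\,d\sigma\Big)^{1/p}.
\]
We set $\|\nu\|_{\BMO}=\sup_{x,r}\osc_2(x,r)$. We write $\nu\in\VMO$ if $\osc_2(x,r)\to0$ as $r\to0$ uniformly in $x\in\Sigma$, and $\nu\in\VMO_{loc}$ if the convergence is locally uniform.
\end{definition}

Because $|\nu|=1$, we always have
\begin{equation}\label{osc.eq}
1-|\nu_{x,r}|\le\osc_1(x,r)\le\osc_2(x,r)=\big(1-|\nu_{x,r}|^2\big)^{1/2}\le1 .
\end{equation}
We assume only a bound on $\osc_1$ in the positive result, and we prove a bound on $\osc_2$ for the counterexample.

\section{The BMO norm controls flatness for all sets of finite perimeter}

We prove the flatness theorem in a local form. Here $n\ge1$.

\begin{theorem}\label{main.thm}
Let $E\subset\ree$ have locally finite perimeter, and let $Q\in\Sigma$, $r>0$ and $0<\delta<1$. Suppose that
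\begin{equation}\label{hyp.eq}
\osc_1(x,s)\le\delta\qquad\text{whenever $x\in\Sigma$ and $B(x,s)\subset B(Q,4r)$.}
\end{equation}
Then the following hold, with $c$ and $C$ depending only on $n$.
\begin{enumerate}
\item[(i)] The measures $\sigma$ and $H^n|_\Sigma$ agree in $B(Q,4r)$, and
\[
c(1-\delta)^nr^n\le H^n(\Sigma\cap B(Q,r))\le\frac{\omega_nr^n}{1-\delta}.
\]
Each of the sets $\om^\pm\cap B(Q,r)$ contains a ball of radius $c(1-\delta)^{2n+2}r$.
\item[(ii)] We have $\Theta(Q,r)\le C\delta$. Moreover, with $e=\nu_{Q,r}/|\nu_{Q,r}|$,
\begin{align*}
\{y\in B(Q,r):(y-Q)\cdot e<-C\delta r\}&\subset\om^+,\\
\{y\in B(Q,r):(y-Q)\cdot e>C\delta r\}&\subset\om^-.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{osc.eq}, every set satisfies \eqref{hyp.eq} with $\delta=1$, including sets with cusps. So the range of $\delta$ in (i) cannot be enlarged. The wedge $\{x_{n+1}<\theta|x_1|\}$, with $0<\theta<1$, has $\|\nu\|_{\BMO}\le C\theta$ and $\Theta(0,r)\ge c\theta$ for all $r$. So the rate in (ii) cannot be improved. We have not tried to optimize the dependence on $n$.
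\end{remark}

\begin{remark}
Under the added assumption of Ahlfors regularity, and with constants depending on it, flatness is due to \cite{BEGTZ} and the linear height bound is in \cite{MMMMM}. The tools used below are classical. The divergence theorem is used to bound area from above in \cite[Section 2]{BEGTZ}. The differential inequality in Lemma \ref{density.lem} is the one De Giorgi used at points of the reduced boundary (see \cite[Chapter 15]{Ma}), and the final summation over scales is Campanato's. Our observation is that \eqref{hyp.eq} makes De Giorgi's inequality available at every point of $\Sigma$ and at every scale.
\end{remark}

Until the end of the proof we assume \eqref{hyp.eq}, and we call $B(x,s)$ \emph{admissible} if $x\in\Sigma$ and $B(x,s)\subset B(Q,4r)$.

\begin{lemma}\label{density.lem}
If $B=B(x,s)$ is admissible, then
\begin{gather*}
\min\{|B\cap E|,|B\setminus E|\}\ge c(1-\delta)^{n+1}s^{n+1},\\
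c(1-\delta)^ns^n\le\sigma(B)\le\frac{\omega_ns^n}{1-\delta}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $B_t=B(x,t)$ and $m(t)=|E\cap B_t|$. For a.e.\ $t<s$ we have $m'(t)=H^n(E\cap\partial B_t)$, and by \cite[Lemma 15.12]{Ma} the Gauss--Green measure of $E\cap B_t$ is
\[
\mu|_{B_t}+\frac{y-x}{t}\,H^n|_{E\cap\partial B_t}.
\]
The Gauss--Green measure of a bounded set has integral zero. Together with \eqref{osc.eq} and \eqref{hyp.eq}, this gives
\[
(1-\delta)\sigma(B_t)\le|\mu(B_t)|=\Big|\int_{E\cap\partial B_t}\frac{y-x}{t}\,dH^n(y)\Big|\le\min\{\omega_nt^n,m'(t)\}.
\]
For the bound $\omega_nt^n$ we used that the positive part of $v\cdot(y-x)/t$ has integral $\omega_nt^n$ over $\partial B_t$, for every unit vector $v$. Letting $t\uparrow s$ proves the upper bound on $\sigma(B)$.

The isoperimetric inequality for $E\cap B_t$ now gives
\[
c\,m(t)^{\frac n{n+1}}\le\sigma(B_t)+m'(t)\le\frac{2}{1-\delta}\,m'(t).
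\]
The function $m$ is absolutely continuous, and $m(t)>0$ because $x\in\Sigma$. Integrating, we get $m(s)^{1/(n+1)}\ge c(1-\delta)s$. The complement of $E$ also satisfies \eqref{hyp.eq}, so it obeys the same bound. The lower bound on $\sigma(B)$ follows from the relative isoperimetric inequality in $B$.
\end{proof}

In the next two lemmas we assume $\delta\le\delta_0$, where $\delta_0=\delta_0(n)\le1/2$ is small. For an admissible ball $B=B(x,s)$ let $e_B=\nu_{x,s}/|\nu_{x,s}|$. Since $|e_B-\nu_{x,s}|\le\delta$, Lemma \ref{density.lem} gives
\begin{equation}\label{tilt.eq}
\int_B|\nu-e_B|\,d\sigma\le2\delta\sigma(B)\le C\delta s^n .
\end{equation}

\begin{lemma}\label{halfspace.lem}
If $B=B(x,2s)$ is admissible, there is an affine function $h_B$ with $\nabla h_B=e_B$ and $|h_B(x)|\le s/4$ such that
\[
\big|(E\mathbin{\triangle}\{h_B<0\})\cap B(x,s)\big|\le C\delta s^{n+1}.
\]
\end{lemma}

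\begin{proof}
We may assume $x=0$, $s=1$ and $e_B=e_{n+1}$. Write points as $(y',t)$, let $U$ be the unit ball of $\rn$, and note that the closure of $U\times(-1,1)$ lies in $B$. Put $u=\chi_E$ and $f(t)=\fint_Uu(y',t)\,dy'$.

Since $Du=-\nu\sigma$, both $|D_{y'}u|$ and the positive part of $D_tu$ are at most $|\nu-e_{n+1}|\sigma$. By \eqref{tilt.eq}, each has mass at most $C\delta$ in $B$. The first bound and the Poincar\'e inequality on horizontal slices (applied to mollifications of $u$) give
\[
\int_{-1}^12f(1-f)\,dt=\int_{-1}^1\fint_U|u(y',t)-f(t)|\,dy'\,dt\le C\delta .
\]
The second bound shows that the positive variation of $f$ on $(-1,1)$ is at most $C\delta$. Hence the nonincreasing function $\tilde f(t)=\operatorname{ess\,inf}_{(-1,t)}f$ satisfies $|f-\tilde f|\le C\delta$ a.e.

Choose $b\in[-1,1]$ so that $\tilde f\ge1/2$ on $(-1,b)$ and $\tilde f\le1/2$ on $(b,1)$. Then, almost everywhere,
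\[
|f-\chi_{(-1,b)}|\le\min\{\tilde f,1-\tilde f\}+C\delta\le2f(1-f)+C\delta .
\]
Integrating in $t$, we see that $E\mathbin{\triangle}\{t<b\}$ has measure at most $C\delta$ in $U\times(-1,1)$. If $|b|>1/4$, then $E$ or its complement has measure at most $C\delta$ in $B(0,1/4)$. This contradicts Lemma \ref{density.lem} when $\delta_0$ is small. We take $h_B=t-b$.
\end{proof}

\begin{lemma}\label{compare.lem}
Let $B=B(x,2s)$ and $B'=B(x',4s)$ be admissible, with $|x-x'|\le s$. Then $|e_B-e_{B'}|\le C\delta$, and $|h_B-h_{B'}|\le C\delta s$ on $B(x,s)$.
\end{lemma}

\begin{proof}
Since $B\subset B'$, \eqref{tilt.eq} gives $|e_B-e_{B'}|\sigma(B)\le C\delta s^n$. The first claim follows from Lemma \ref{density.lem}. Therefore, with $\gamma=h_{B'}(x)-h_B(x)$, we have $|h_{B'}-h_B-\gamma|\le C_1\delta s$ on $B(x,s)$. We are done unless $|\gamma|>2C_1\delta s$.

Suppose that $\gamma>2C_1\delta s$, the other case being symmetric, and let $w=\min\{\gamma/2,s/4\}$. The slab $B(x,s)\cap\{-w<h_B<0\}$ has measure at least $cws^n$, because $|h_B(x)|\le s/4$. On this slab $h_{B'}>0$. But by Lemma \ref{halfspace.lem}, the sets $\{h_B<0\}$ and $\{h_{B'}<0\}$ differ in $B(x,s)$ by measure at most $C\delta s^{n+1}$. So $w\le C\delta s$. For small $\delta_0$ this forces $w=\gamma/2$, and hence $\gamma\le C\delta s$.
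\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
(i) By Lemma \ref{density.lem}, every point of $\Sigma\cap B(Q,4r)$ is in the essential boundary of $E$. That boundary differs from $\partial^*E$ by an $H^n$-null set, by Federer's theorem \cite[Theorem 16.2]{Ma}. This proves the first assertion, and the area bounds follow from the same lemma.

Let $0<\lambda\le1/2$, and take a maximal $\lambda r$-separated subset of $\Sigma\cap B(Q,r)$. By Lemma \ref{density.lem} it has at most $C(1-\delta)^{-n-1}\lambda^{-n}$ points. So the points of $B(Q,r/2)$ at distance less than $\lambda r$ from $\Sigma$ form a set of measure at most $C(1-\delta)^{-n-1}\lambda r^{n+1}$. If $\lambda=c(1-\delta)^{2n+2}$ with $c$ small, this is less than the measure of either $E$ or its complement in $B(Q,r/2)$. Hence each of $\om^\pm$ contains a point of $B(Q,r/2)$ at distance at least $\lambda r$ from $\Sigma$, and then it contains the ball of radius $\lambda r$ about that point.

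(ii) If $\delta>\delta_0$, the claims are trivial with $C=2/\delta_0$. So assume $\delta\le\delta_0$, and put $h=h_{B(Q,4r)}$. For $y\in\Sigma\cap B(Q,r)$ the balls $B_k=B(y,2^{1-k}r)$, $k\ge0$, are admissible, and $h_{B_k}(y)\to0$ by Lemma \ref{halfspace.lem}. Lemma \ref{compare.lem} gives
\[
|h(y)|\le|h(y)-h_{B_0}(y)|+\sum_{k\ge0}|h_{B_k}(y)-h_{B_{k+1}}(y)|\le C\delta r .
\]
In particular $|h(Q)|\le C\delta r$. Two more applications of Lemma \ref{compare.lem} give $|\nabla h-e|\le C\delta$, so that $|h(y)-(y-Q)\cdot e|\le C\delta r$ throughout $B(Q,r)$. Consequently there is $\tau=C\delta\le1/4$ such that the two caps
\[
K^\pm=\{y\in B(Q,r):\ \mp(y-Q)\cdot e>\tau r\}
\]
miss $\Sigma$, with $h<0$ on $K^+$ and $h>0$ on $K^-$. Each cap is convex, so it lies in $\om^+$ or in $\om^-$. Each has measure at least $cr^{n+1}$, so for small $\delta_0$ Lemma \ref{halfspace.lem} forces $K^\pm\subset\om^\pm$.

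Finally let $P=Q+e^\perp$. Every point of $\Sigma\cap B(Q,r)$ is within $\tau r$ of $P\cap B(Q,r)$. If $z\in P\cap B(Q,r)$, the two points $Q+(1-2\tau)(z-Q)\pm2\tau re$ lie in different caps. The segment joining them therefore contains a point of $\Sigma\cap B(Q,r)$, and this point is within $4\tau r$ of $z$. Thus $\Theta(Q,r)\le5\tau$.
\end{proof}

\subsection{Applications to Chord-Arc Surfaces with Small Constant}

The following global statement contains the main theorem of \cite{BE}, with neither of its geometric hypotheses.

\begin{corollary}\label{global.cor}
Let $E$ have locally finite perimeter, and let $0<\delta<1$ and $0<R\le\infty$. Suppose that $\osc_1(x,s)\le\delta$ for all $x\in\Sigma$ and $s<R$. Then $E$ agrees a.e.\ with the open set $\om^+$, and $\partial\om^+=\Sigma$. Up to scale $R/4$, the set $\Sigma$ is Ahlfors regular, $\om^+$ satisfies the two-sided corkscrew condition, and $\Theta\le C\delta$.

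If instead $\nu\in\VMO_{loc}$, then $\Sigma$ is vanishing Reifenberg flat.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main.thm} at every $Q\in\Sigma$ and $r<R/4$. The area bound shows that $|\Sigma|=0$, and the corkscrew balls show that $\Sigma=\partial\om^+$. If $\nu\in\VMO_{loc}$, then for each $\delta>0$ and each compact $K$, \eqref{hyp.eq} holds for all $Q\in\Sigma\cap K$ once $r$ is small enough.
\end{proof}

\begin{definition}[Chord-Arc Surface, \cite{Se1}]\label{cassc.def}
Let $\Sigma\subset\ree$ be a smooth connected hypersurface such that $\Sigma\cup\{\infty\}$ is smoothly embedded in $\mathbb S^{n+1}$. It is a chord-arc surface with constant $\gamma$ if, for all $x\in\Sigma$ and $r>0$,
\[
\osc_1(x,r)\le\gamma\qquad\text{and}\qquad\sup_{y\in\Sigma\cap B(x,r)}|(y-x)\cdot\nu_{x,r}|\le\gamma r .
\]
\end{definition}

\begin{corollary}\label{cassc.cor}
The first inequality in Definition \ref{cassc.def} implies the second, with $C(n)\gamma$ in place of $\gamma$.
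\end{corollary}

\begin{proof}
This is trivial if $\gamma\ge1$. Otherwise apply Theorem \ref{main.thm}(ii) to one of the two components of $\ree\setminus\Sigma$.
\end{proof}

\section{Small BMO norm does not imply bi-Lipschitz flat}

From now on $n\ge2$. This restriction is necessary, since arc length gives a bi-Lipschitz parameterization of a chord-arc curve.

\begin{theorem}\label{example.thm}
For every $n\ge2$ and $\delta>0$ there is a domain $\om\subset\ree$ of locally finite perimeter, the image of a half-space under a homeomorphism of $\ree$, such that:
\begin{enumerate}
\item[(i)] $\|\nu\|_{\BMO}\le\delta$ and $\nu\in\VMO$;
\item[(ii)] no nonempty relatively open subset of $\partial\om$ admits a bi-Lipschitz embedding into $\rn$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(iii)] there are smooth chord-arc surfaces $\Sigma_k\subset\ree$ with constant $\delta$, each equal to a hyperplane outside a compact set, such that for every $L$ only finitely many $\Sigma_k$ are $L$-bi-Lipschitz images of $\rn$.
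\end{enumerate}
\end{theorem}

Part (iii) answers \cite[Question 7]{HS}, where the surfaces are smooth and the issue is a uniform bound on the bi-Lipschitz constant.

The surface is made by adding sparse bumps at a sequence of scales. In one generation the bumps have spacing $\ell$, radius $a\ell$ and slope $\theta$, so they alter a fraction of about $a^n$ of the surface. Given a parameterization, we bend a segment of $\rn$ so that its image runs over the tops of many bumps. We find that some shorter segment is stretched more than the original one, by a factor $1+\kappa(\theta^2a)^{(n+1)/2}$. Since $(n+1)/2<n$, the gains in stretching can have infinite sum while the altered fractions have a small sum.

\begin{remark}
The closest earlier example is due to Bishop \cite{Bi}. He constructed an Ahlfors regular, linearly locally connected surface in $\mathbb R^3$ that is not bi-Lipschitz equivalent to the plane. We owe to his argument the idea that bending a curve slightly in the parameter space costs length only to second order. He bends curves to avoid the holes of a carpet, while we bend them to hit bumps. Forcing the stretch to grow along a sequence of shrinking segments is a device found in \cite{BK,Mc,La}.
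\end{remark}

We need only one property of a bump.

\begin{definition}[Tip]
A point $w$ of a set $S\subset\ree$ is an $(\eta,\rho)$-tip of $S$ if $|p-q|\le(2-\eta)\rho$ for all $p,q\in S\cap\partial B(w,\rho)$.
\end{definition}

Given a map $G$ and a segment $I=[p,q]\subset\rn$, write $|I|=|p-q|$ and call
\[
A(I)=\frac{|G(p)-G(q)|}{|p-q|}
\]
the \emph{stretch} of $I$.

\begin{lemma}\label{stretch.lem}
For every $L\ge1$ there is $\kappa=\kappa(n,L)>0$ with the following property. Let $0<\eta\le1$, $0<a\le1/3$ and $\ell>0$, and put $g=(\eta a)^{(n+1)/2}$. Let $I\subset\rn$ be a segment with $|I|\ge\ell/(\kappa g)$, let $N$ be its closed $L\ell$-neighborhood, and let $G:N\to S$ be an $L$-bi-Lipschitz embedding. Suppose that each point of $I$ is within distance $L\ell$ of a point $y$ such that $G(y)$ is an $(\eta,a\ell)$-tip of $S$. Then there is a segment $I'\subset N$ with
\[
|I'|\ge a\ell/L\qquad\text{and}\qquad A(I')\ge(1+\kappa g)A(I).
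\]
\end{lemma}

\begin{proof}
After dilating the domain and the target, we may assume $\ell=1$ and $I=[0,Te_1]$. Taking $\kappa$ small, we have $T\ge12L$. For each integer $k$ with $1\le k\le T/(3L)-1$, choose $y_k$ with $|y_k-3Lke_1|\le L$ such that $G(y_k)$ is a tip. There are at least $T/(6L)$ of these points. The first coordinates of $0,y_1,y_2,\dots,Te_1$ increase by at least $L$ at each step.

The projections of the $y_k$ onto $e_1^\perp$ lie in an $(n-1)$-dimensional ball of radius $L$. Let $\phi=(\eta a)^{1/2}$, and cover that ball by at most $C(L/\phi)^{n-1}$ sets of diameter at most $\phi$. By the pigeonhole principle, there is a subsequence $w_1,\dots,w_m$ of the $y_k$ whose projections are within $\phi$ of one another, with
\[
c_1\phi^{n-1}T\le m\le T,\qquad c_1=c_1(n,L)>0 .
\]
Put $X=m\eta a/L$, and require $\kappa\le c_1/(8L^2)$. Since $\phi^{n+1}=g$ and $gT\ge1/\kappa$,
\begin{equation}\label{X.eq}
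8L\le\frac{c_1}{L}\,gT\le X\le T .
\end{equation}

Let $w_0=0$ and $w_{m+1}=Te_1$, and let $\Gamma$ be the polygonal path with vertices $w_0,\dots,w_{m+1}$. It lies in the convex set $N$. The length of the first or last side exceeds the increment of the first coordinate by at most $L$. For any other side the excess is at most $\phi^2/(2L)$, because $\sqrt{d^2+\phi^2}\le d+\phi^2/(2d)$ and the increment $d$ is at least $L$. By \eqref{X.eq},
\begin{equation}\label{length.eq}
\operatorname{length}(\Gamma)\le T+2L+\frac{m\phi^2}{2L}\le T+\frac34X .
\end{equation}

For $1\le i\le m$ we have $|G(w_{i\pm1})-G(w_i)|\ge1>a$. So there are points $w_i^\pm\in[w_i,w_{i\pm1}]$ with $|G(w_i^\pm)-G(w_i)|=a$. They satisfy $a/L\le|w_i^\pm-w_i|\le La\le L/3$. Since each side has length at least $L$, the points
\[
w_0,\ w_1^-,\ w_1,\ w_1^+,\ w_2^-,\ \dots,\ w_m,\ w_m^+,\ w_{m+1}
\]
occur in this order along $\Gamma$, and they cut it into segments $J$ of length at least $a/L$. Because $G(w_i)$ is a tip,
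\[
|G(w_i^-)-G(w_i^+)|\le|G(w_i^-)-G(w_i)|+|G(w_i)-G(w_i^+)|-\eta a .
\]
Apply the triangle inequality to the images of the listed points, leaving out $w_1,\dots,w_m$. This gives
\[
A(I)\,T\le\sum_JA(J)|J|-m\eta a .
\]
Let $I'$ be a segment $J$ of largest stretch. Since $m\eta a=LX\ge A(I)X$, we obtain from \eqref{length.eq} and \eqref{X.eq}
\[
\frac{A(I')}{A(I)}\ge\frac{T+X}{T+\frac34X}\ge1+\frac{X}{7T}\ge1+\frac{c_1}{7L}\,g\ge1+\kappa g .\qedhere
\]
\end{proof}

We now build the domain. Since $n\ge2$, we can fix $\alpha$ and $\beta>0$ with
\[
\frac1n<\alpha<\frac2{n+1},\qquad\alpha+2\beta=\frac2{n+1}.
\]
Let $0<\eps\le1/100$ be small, depending on $n$ and $\delta$. For $j\ge1$ set
\[
a_j=\eps j^{-\alpha},\qquad\theta_j=\eps j^{-\beta},\qquad\eta_j=\theta_j^2/4,\qquad g_j=(\eta_ja_j)^{(n+1)/2}.
\]
Then $g_j$ is a positive constant times $1/j$, and
\begin{equation}\label{sums.eq}
\theta_j\to0,\qquad\sum_ja_j^n\le C\eps^2,\qquad\sum_jg_j=\infty .
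\end{equation}
Fix $\psi\in C_c^\infty(B(0,1/2))$ with $0\le\psi\le1=\psi(0)$ and $|\nabla\psi|\le4$.

Start from $\om_0=\{x_{n+1}<0\}$. We will define smooth domains $\om_j$, each agreeing with $\om_0$ outside a compact set. Their boundaries, normals, surface measures and Gauss--Green measures are denoted by $\Sigma_j$, $\nu_j$, $\sigma_j$ and $\mu_j$. Given $\om_{j-1}$, choose $\ell_j>0$ so small that the following three conditions hold, and put $\rho_j=a_j\ell_j$.
\begin{enumerate}
\item[(a)] For each $z\in\Sigma_{j-1}$, the domain $\om_{j-1}$ agrees in $B(z,5\ell_j)$ with the region below the graph of a $(\theta_j/8)$-Lipschitz function on the tangent plane at $z$.
\item[(b)] $\ell_j\le4^{-j}$, and $\ell_j\le g_j\theta_{j-1}\rho_{j-1}/j$ if $j\ge2$.
\item[(c)] $|\{x\in B(0,j):\dist(x,\Sigma_{j-1})\le\ell_j\}|\le1/j$.
\end{enumerate}
This is possible because $\Sigma_{j-1}$ is smooth, and flat outside a compact set. Let $Z_j$ be a maximal $\ell_j$-separated subset of $\Sigma_{j-1}\cap B(0,j)$, and define
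\[
\Phi_j(x)=x+\theta_j\rho_j\sum_{z\in Z_j}\psi\Big(\frac{x-z}{\rho_j}\Big)\nu_{j-1}(z),\qquad\om_j=\Phi_j(\om_{j-1}).
\]
The summands have disjoint supports, so $\|D\Phi_j-\mathrm{Id}\|\le4\theta_j$. Thus $\Phi_j$ is a $2$-bi-Lipschitz diffeomorphism of $\ree$. It moves points by at most $\theta_j\rho_j$, and it is the identity outside the balls $B(z,\rho_j/2)$, $z\in Z_j$.

Let $\Psi_0=\mathrm{Id}$ and $\Psi_j=\Phi_j\circ\Psi_{j-1}$, and put $\tau_j=\sum_{i>j}\theta_i\rho_i$. By (b) we have $\theta_{j+1}\rho_{j+1}\le\theta_j\rho_j/16$. Hence $\tau_j\le2\theta_{j+1}\rho_{j+1}$, and
\begin{equation}\label{tau.eq}
\tau_j\le\ell_{j+1}/4\quad(j\ge0),\qquad\tau_j\le\theta_j\rho_j/8\quad(j\ge1).
\end{equation}
Also $|\Psi_j^{-1}-\Psi_{j-1}^{-1}|\le2^{j-1}\theta_j\rho_j\le2^{-j}$. So both $\Psi_j$ and $\Psi_j^{-1}$ converge uniformly, and $\Psi=\lim\Psi_j$ is a homeomorphism of $\ree$ with $|\Psi-\Psi_j|\le\tau_j$. We define
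\[
\om=\Psi(\om_0),\qquad\Sigma=\partial\om=\Psi(\Sigma_0).
\]
Every point of $\Sigma$ is within $\tau_j$ of $\Sigma_j$, and conversely. By (c) and \eqref{tau.eq}, $|\Sigma|=0$. The convergence of $\Psi_j^{-1}$ shows that $\chi_{\om_j}\to\chi_\om$ pointwise off $\Sigma$, and hence in $L^1_{loc}$.

\begin{lemma}\label{bmo.lem}
If $\eps$ is small, then $\om$ has locally finite perimeter and $\spt\sigma=\Sigma$. Its normal satisfies $\|\nu\|_{\BMO}\le C\eps$ and $\nu\in\VMO$. Also $\|\nu_k\|_{\BMO}\le C\eps$ for every $k$.
\end{lemma}

\begin{proof}
Put $\ell_0=\infty$ and $\theta_0=0$.

\emph{Small scales.} Let $j\ge0$, and let $B=B(x,r)$ with $x\in\ree$ and $r\le\ell_j$. We claim that
\begin{equation}\label{small.eq}
\begin{gathered}
\sigma_j(B)\le C_0r^n,\qquad\sigma_j(B)\ge c_0r^n\ \text{ if }\dist(x,\Sigma_j)\le r/2,\\
|\nu_j-e|\le C\theta_j\ \text{ on $\Sigma_j\cap B$, for some unit vector $e$.}
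\end{gathered}
\end{equation}
This is clear for $j=0$. If $j\ge1$ and $y=\Phi_j(y')\in\Sigma_j\cap B$, then $B\subset\Phi_j(B(y',4r))$. If also $|y-x|\le r/2$, then $\Phi_j(B(y',r/4))\subset B$. The map $\Phi_j$ changes areas by bounded factors and turns normals by at most $C\theta_j$. So \eqref{small.eq} follows from (a) at $y'$.

\emph{Large scales.} Let $j\ge1$ and $r\ge\ell_j$. The measures $\mu_j$ and $\mu_{j-1}$ agree outside the balls $B(z,\rho_j)$, $z\in Z_j$. By \eqref{small.eq} and (a),
\[
(\sigma_j+\sigma_{j-1})(B(z,\rho_j))\le C\rho_j^n\le Ca_j^n\,\sigma_{j-1}(B(z,\ell_j/2)).
\]
The balls $B(z,\ell_j/2)$ are disjoint, and $B(z,\ell_j/2)\subset B(x,2r)$ whenever $B(z,\rho_j)$ meets $B(x,r)$. Therefore
\begin{equation}\label{large.eq}
|\mu_j-\mu_{j-1}|(B(x,r))\le Ca_j^n\,\sigma_{j-1}(B(x,2r)).
\end{equation}
Let $\Lambda_j=\sup_{x,r}r^{-n}\sigma_j(B(x,r))$. By \eqref{small.eq} and \eqref{large.eq}, we have $\Lambda_0\le C_0$ and $\Lambda_j\le\max\{C_0,(1+Ca_j^n)\Lambda_{j-1}\}$. So $\Lambda_j\le C$ for all $j$, by \eqref{sums.eq}, and the right side of \eqref{large.eq} is at most $Ca_j^nr^n$.

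It follows that $\mu_j$ converges in total variation on every ball. The limit is $\mu=-D\chi_\om$, so $\om$ has locally finite perimeter. With $s_j=\sum_{i>j}a_i^n$,
\begin{equation}\label{tail.eq}
|\mu-\mu_j|(B(x,r))\le Cs_jr^n\qquad\text{for }r\ge\ell_{j+1}.
\end{equation}
Since $\Sigma$ is the common boundary of the disjoint open sets $\om$ and $\ree\setminus\overline\om$, we have $\spt\sigma=\Sigma$.

\emph{Oscillation.} Let $B=B(x,r)$ with $x\in\Sigma$, and choose $j\ge0$ with $\ell_{j+1}\le r<\ell_j$. By \eqref{tau.eq}, $\dist(x,\Sigma_j)\le r/2$. For small $\eps$, \eqref{small.eq} and \eqref{tail.eq} give $\sigma(B)\ge c_0r^n/2$. With $e$ as in \eqref{small.eq}, they also give
\begin{align*}
\int_B|\nu-e|^2\,d\sigma=2\sigma(B)-2e\cdot\mu(B)
&\le\int_B|\nu_j-e|^2\,d\sigma_j+4|\mu-\mu_j|(B)\\
&\le C(\theta_j^2+s_j)r^n .
\end{align*}
Hence $\osc_2(x,r)^2\le C(\theta_j^2+s_j)$. This is at most $C\eps^2$, and it tends to zero as $r\to0$ because then $j\to\infty$.

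For $\om_k$ and $r\ge\ell_k$, the same computation applies with $\mu_k$ in place of $\mu$. For $r<\ell_k$ the bound is immediate from \eqref{small.eq}.
\end{proof}

Next we check that the later generations do not destroy the earlier bumps.

\begin{lemma}\label{tips.lem}
For $j\ge2$, every point of $\Sigma\cap B(0,j-1)$ is within $2\ell_j$ of an $(\eta_j,\rho_j)$-tip of $\Sigma$.
\end{lemma}

\begin{proof}
For $z\in Z_j$ let $w=\Psi(\Psi_{j-1}^{-1}(z))\in\Sigma$. Then $|w-z|\le\tau_{j-1}$. A point of $\Sigma\cap B(0,j-1)$ is within $\tau_{j-1}$ of $\Sigma_{j-1}\cap B(0,j)$. By the maximality of $Z_j$, it is within $\ell_j+2\tau_{j-1}<2\ell_j$ of one of the points $w$. It remains to show that $w$ is a tip.

Write $\rho=\rho_j$, $\theta=\theta_j$ and $e=\nu_{j-1}(z)$. Since $\Phi_j(z)=z+\theta\rho e$, we have $|w-z-\theta\rho e|\le\tau_j\le\theta\rho/8$. Let $p\in\Sigma\cap\partial B(w,\rho)$, and pick $p'\in\Sigma_j$ with $|p-p'|\le\tau_j$. Then $\rho/2<|p'-z|<2\rho$. So $p'$ lies in none of the balls $B(z',\rho/2)$, $z'\in Z_j$, and therefore $p'\in\Sigma_{j-1}$. By (a), $(p'-z)\cdot e\le\theta\rho/4$. It follows that
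\[
(p-w)\cdot e\le\frac{\theta\rho}4-\theta\rho+2\tau_j\le-\frac{\theta\rho}2 .
\]
If $q$ is another point of $\Sigma\cap\partial B(w,\rho)$, then $|p+q-2w|\ge\theta\rho$. The parallelogram law now gives
\[
|p-q|^2=4\rho^2-|p+q-2w|^2\le(4-\theta^2)\rho^2\le(2-\eta_j)^2\rho^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example.thm}]
Part (i) is Lemma \ref{bmo.lem}, with $\eps$ small.

(ii) Suppose that $W\subset\Sigma$ is nonempty and relatively open, and that $F:W\to\rn$ is $L_0$-bi-Lipschitz. Since $\Sigma$ is homeomorphic to $\rn$, invariance of domain shows that $F(W)$ is open. Fix a closed ball $V\subset F(W)$, and let $G=F^{-1}$ and $L=2L_0$.

The set $G(V)$ is a compact subset of $W$. So for all large $j$ it lies in $B(0,j-1)$, and $W$ contains every point of $\Sigma$ within $2\ell_j$ of it. By Lemma \ref{tips.lem}, each point of $V$ is then within $L\ell_j$ of a point $y$ such that $G(y)$ is an $(\eta_j,\rho_j)$-tip of $\Sigma$.

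Fix a segment $I$ in the interior of $V$, and let $\kappa=\kappa(n,L)$ be as in Lemma \ref{stretch.lem}. Choose $j_0\ge\max\{2,L/\kappa\}$ so large that the previous paragraph applies for all $j>j_0$, and
\[
|I|\ge\rho_{j_0}/L,\qquad\sum_{j>j_0}L\ell_j<\dist(I,\partial V).
\]
Starting from $I_{j_0}=I$, we construct segments $I_j$, each in the closed $L\ell_j$-neighborhood of $I_{j-1}$, such that
\[
|I_j|\ge\rho_j/L\qquad\text{and}\qquad A(I_j)\ge(1+\kappa g_j)A(I_{j-1}).
\]
Suppose $I_{j-1}$ has been chosen. Its closed $L\ell_j$-neighborhood lies in $V$, by the choice of $j_0$. By (b),
\[
|I_{j-1}|\ge\frac{\rho_{j-1}}L\ge\frac{j\ell_j}{Lg_j}\ge\frac{\ell_j}{\kappa g_j}.
\]
So Lemma \ref{stretch.lem} applies and provides $I_j$. We conclude that
\[
L\ge A(I_j)\ge A(I)\prod_{i=j_0+1}^j(1+\kappa g_i)\qquad\text{for all }j>j_0 .
\]
This is impossible, since $A(I)>0$ and $\sum g_i=\infty$.

(iii) By Lemma \ref{bmo.lem} and Corollary \ref{cassc.cor}, the $\Sigma_k$ are chord-arc surfaces with constant $C\eps\le\delta$. Suppose there were $L$-bi-Lipschitz homeomorphisms $G_k:\rn\to\Sigma_k$ for infinitely many $k$. After translations of $\rn$ we may assume $G_k(0)=\Psi_k(0)$, which is a bounded sequence. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to an $L$-bi-Lipschitz embedding $G:\rn\to\Sigma$. Its image is relatively open, by invariance of domain, so $G^{-1}$ contradicts (ii).
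\end{proof}

\begin{remark}
By Corollary \ref{global.cor}, for $\delta<1$ the boundary in Theorem \ref{example.thm} is Ahlfors regular, $C\delta$-flat at all scales, and vanishing Reifenberg flat. Nevertheless it is not even a countable union of bi-Lipschitz images of subsets of $\rn$. Indeed, a bi-Lipschitz embedding into $\rn$ extends to the closure of its domain, and by Baire's theorem one of these closures would have interior in $\Sigma$.
\end{remark}

Theorem \ref{example.thm} also shows that the exponent $p=\infty$ cannot be reached in Semmes' $W^{1,p}$ parameterizations of a surface and estimates of their inverses \cite{Se2}. Our method does not decide whether chord-arc surfaces with small constant have quasisymmetric parameterizations when $n\ge3$ \cite[Question 6]{HS}, because Lemma \ref{stretch.lem} relies on an upper bound for the stretch.

\end{document}
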